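\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bs}[1]{{\boldsymbol #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}

\title[Nucleation and growth in zero range processes]{Nucleation and
growth for a conservative dynamics in infinite volume: the decay of
the supersaturated state in totally asymmetric zero range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Particles on $\bb Z$ jump to the right, leaving a site which holds $k$
of them at rate $g(k)$. We assume that $g(k)=1+\alpha/k+O(k^{-2})$
with $\alpha>3$, or that $g(k)=1+bk^{-\gamma}$ with $0<\gamma<1$. The
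system starts from the metastable fluid with current $1+h$, slightly
above the critical value $1$. We determine how this state decays as
$h\downarrow0$. Its lifetime is $T=(\chi/I)^{1/2}$, where $\chi$ is
the critical compressibility and $I$ an explicit nucleation rate. On
this scale the dynamics converges to a Kolmogorov--Johnson--Mehl--Avrami
model: condensates are born at the points of a space-time Poisson
process, and each one depletes a cone. The fraction of the fluid still
supersaturated at time $tT$ is $e^{-t^2/2}$, and the masses of the
condensates follow a truncated Gaussian law.
\end{abstract}

\maketitle

\section{Introduction}

A supersaturated vapor in a large vessel does not condense at a single
place. Droplets appear at random points and times, grow, and exhaust
the vapor around them. The classical theory of nucleation and growth
\cite{ko,jom,av} postulates that the nuclei form a Poisson process in
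space-time and that each of them converts a cone.

For non-conservative spin dynamics in infinite volume, this picture has
been confirmed at the level of the logarithm of the lifetime
\cite{ds,ss,cm}, by arguments which use attractiveness. For
conservative dynamics, the results of \cite{hos,bhs,bghnos} concern the
first supercritical droplet in a finite, possibly exponentially large,
volume. In infinite volume the first droplet appears at once, and one
has to follow a fluid which is being drained by many of them.

Condensing zero range processes \cite{ev,gss} are a basic testing
ground for metastability. On a fixed finite set, the motion of the
condensate was obtained by Beltr\'an and Landim \cite{bl} in the
reversible case, by Landim \cite{la} in the totally asymmetric case,
and by Seo \cite{se} for general non-reversible dynamics. The
thermodynamic limit of the symmetric process is treated in \cite{agl},
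and the merging of macroscopic clusters on a fixed set in
\cite{bjl,bcl}. In all these works the excess mass is condensed from
the start.

Here we study the metastability of the fluid itself, on $\bb Z$. The
results cover the dynamics of \cite{la}, under the same hypothesis
$\alpha>3$, and the rates of \cite{ev} for which the lifetime is a
stretched exponential. The dynamics is fixed and only the
supersaturation vanishes, as the magnetic field does in \cite{ss}. We
obtain the lifetime with its prefactor and the space-time scaling limit
of the decay. We know of no earlier derivation of the
Kolmogorov--Johnson--Mehl--Avrami law from a conservative particle
system.

The process is neither reversible nor attractive, and there are two
main difficulties. First, a nucleus is produced by two rare events of
equal cost: too many arrivals and too few departures. The fluctuation
responsible for the arrivals travels with the fluid and visits many
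sites, so that nucleations could come in bunches. We exclude this in
Section \ref{sec4}. Second, a growing condensate releases far more free
energy than is needed to create another one, and could set off a chain
reaction. We show in Section \ref{sec5} that nothing it does is felt
ahead of the characteristic line. Behind this line, an entropy balance
forces the fluid to be critical (Section \ref{sec6}).

\smallskip\noindent{\bf Supersaturation.} The metastable state
considered below is a restricted ensemble in the sense of Penrose and
Lebowitz \cite{pl}. For the zero range process it was introduced by
Kaupu\v zs, Mahnke and Harris \cite{kmh}, as a model of free traffic
before the appearance of jams. They computed the first nucleation time
in a finite system by treating the sites as independent, and pointed
out that their formula fails in the thermodynamic limit. Chleboun and
Grosskinsky \cite{cg} analyzed the coexistence of this fluid with the
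condensed phase in finite systems.

\section{Notation and results}
\label{sec2}

Let $g:\bb N\to\bb R_+$ satisfy $g(0)=0$, $g(k)>0$ for $k\ge1$, and one
of the following conditions:
\begin{enumerate}
\item[({\bf P})] $g(k)=1+\alpha/k+O(k^{-2})$ for some $\alpha>3$;
\item[({\bf S})] $g(k)=1+bk^{-\gamma}$ for large $k$, where $b>0$ and
$0<\gamma<1$.
\end{enumerate}
The rates $g(k)=[k/(k-1)]^\alpha$ of \cite{la} satisfy ({\bf P}). Let
$\eta(t)$ be the process on $\bb N^{\bb Z}$ with generator
\begin{equation*}
(\mc LF)(\eta)=\sum_{x\in\bb Z}g(\eta_x)\,
\{F(\eta-\delta_x+\delta_{x+1})-F(\eta)\}\;.
\end{equation*}
Since $g$ is bounded, it is built from independent marked Poisson
clocks, one at each site. Denote by $D_x(t)$ the number of jumps from
$x$ to $x+1$ during $[0,t]$.

\smallskip\noindent{\bf The critical fluid.} Let $a(k)=g(1)\cdots
g(k)$, $a(0)=1$, and
\begin{equation*}
\nu(k)=\frac1{Z\,a(k)}\;,\qquad Z=\sum_{k\ge0}\frac1{a(k)}\;\cdot
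\end{equation*}
Denote by $\rho_c$ and $\chi$ the mean and the variance of $\nu$. The
product of copies of $\nu$ is the densest homogeneous stationary
product measure. Its current is $1$.

\smallskip\noindent{\bf The supersaturated fluid.} For small $h>0$, let
\begin{equation*}
\varphi=1+h\;,\qquad \pi(k)=\frac{\varphi^k}{a(k)}\;,\qquad
k_h=\max\{k:g(k)\ge\varphi\}\;.
\end{equation*}
Thus $k_h$ is the size above which a cluster fed at rate $\varphi$
tends to grow. We assume that the variables $\eta_x(0)$ are
independent, with law proportional to $\pi(k)\mb 1\{k\le k_h\}$. Define
the nucleation rate, the time scale and the length scale by
\begin{equation*}
I=\Big(Z\sum_{k\ge0}\frac1{\pi(k)}\Big)^{-1}\;,\qquad
T=\sqrt{\chi/I}\;,\qquad L=T/\chi\;,
\end{equation*}
so that $ILT=1$. Under ({\bf P}), $a(k)\sim Ak^\alpha$ for some $A>0$.
With $\Gamma$ standing for Euler's function,
\begin{equation*}
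\begin{aligned}
T&\sim\sqrt{\chi ZA\,\Gamma(\alpha+1)}\;h^{-(\alpha+1)/2}
&&\text{under ({\bf P})}\;,\\
\log T&\sim\frac{\gamma\,b^{1/\gamma}}{2(1-\gamma)}\;
h^{-(1-\gamma)/\gamma}&&\text{under ({\bf S})}\;.
\end{aligned}
\end{equation*}

\smallskip\noindent{\bf Nucleation and growth.} Let $\mc P$ be a
Poisson point process of unit intensity on $\bb R\times\bb R_+$. A
point $(z,s)$ of $\mc P$ covers the cone $\{(x,t):z\le x\le z+t-s\}$,
so that $x$ is first covered at time
\begin{equation*}
\theta(x)=\inf\{s+x-z:(z,s)\in\mc P\,,\ z\le x\}\;.
\end{equation*}
The function $\theta$ increases with slope one and has isolated
downward jumps, at the points of $\mc P$ which lie in no other cone. We
compare it with the excess current
\begin{equation*}
J_h(x,t)=\frac{D_{\lfloor xL\rfloor}(tT)-tT}{hT}\;\cdot
\end{equation*}

\begin{theorem}
\label{mt1}
Assume {\rm({\bf P})} or {\rm({\bf S})}, and fix $x_0$, $t_0>0$. As
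$h\downarrow0$, the process $x\mapsto J_h(x,\cdot)$ converges in
distribution, in the Skorohod space $D([0,x_0],D([0,t_0],\bb R))$, to
$x\mapsto J(x,\cdot)$, where
\begin{equation*}
J(x,t)=t\wedge\theta(x)\;.
\end{equation*}
\end{theorem}

In words, the current at the site $xL$ equals $1+h$ up to time
$\theta(x)T$, and then drops to $1$. The second result tells where the
excess mass goes. Put $M_t(z)=t\wedge\theta(z-)-t\wedge\theta(z)$.

\begin{theorem}
\label{mt2}
Assume {\rm({\bf P})} or {\rm({\bf S})}, and fix $t$, $x>0$. The
following limits hold in distribution as $h\downarrow0$.
\begin{enumerate}
\item[({\bf A1})] $J_h(0,t)\to t\wedge\theta(0)$, and
$\mb P[\theta(0)>t]=e^{-t^2/2}$.
\item[({\bf A2})] The point process of the pairs
$(y/L,\eta_y(tT)/hT)$, $y\in\bb Z$, converges vaguely on
$\bb R\times(0,\infty)$ to that of the pairs $(z,M_t(z))$. The limit
has intensity $e^{-u^2/2}\mb 1\{u<t\}\,dz\,du$.
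\item[({\bf A3})] We have
\begin{equation*}
\frac1{hT}\sum_{0<y\le xL}[\eta_y(tT)-\rho_c]\;\longrightarrow\;
\int_0^x\mb 1\{\theta(y)>t\}\,dy+\sum_{0<z\le x}M_t(z)\;.
\end{equation*}
\end{enumerate}
\end{theorem}

Property ({\bf A1}) is Avrami's law. By ({\bf A2}) and ({\bf A3}), a
fraction $e^{-t^2/2}$ of the excess mass is still in the fluid at time
$tT$, and the rest sits on isolated sites holding of order $hT$
particles each.

For the rates in ({\bf P}), $\alpha>3$ is exactly the condition for
$\chi$ to be finite. The theorems say nothing about clusters of size
$o(hT)$ or about the later coarsening of the condensates. Total
asymmetry and the form of the initial state are used in an essential
way, through Lemma \ref{s02}.

\section{Birth of a cluster}
\label{sec3}

Limits are taken as $h\downarrow0$, and $c$, $C$ are positive constants
independent of $h$. Under ({\bf S}), $X\lesssim Y$ means $X\le
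I^{-o(1)}Y$; in particular every power of $1/h$ is $\lesssim1$. Let
\begin{equation*}
K=\lceil h^{-1}\log\log h^{-1}\rceil\ \text{ under ({\bf P})}\;,\qquad
K=k_h+\lceil k_h^{(3+\gamma)/4}\rceil\ \text{ under ({\bf S})}\;.
\end{equation*}
Then $k_h<K=o(hT)$. We say that $x$ \emph{nucleates} at the first time
$\tau_x$ at which $\eta_x\ge K$. Let $m$ be the probability measure
proportional to $\pi(k)\mb 1\{k<K\}$, and set
\begin{equation*}
H(k)=\sum_{j<k}\frac1{\pi(j)}\;,\qquad q(k)=\frac1{\pi(k)H(k)}\;,\qquad
\bar s=\log(1/h)\sum_{k=1}^{K-1}\frac1{q(k)}\;\cdot
\end{equation*}
Since $q(k)\le a(k)/\sum_{j<k}a(j)$, the function $q$ is bounded and
vanishes at infinity, uniformly in $h$. Under ({\bf P}) we have
$\varphi^K\le C\log K$, whence
\begin{equation}
\label{01}
\begin{gathered}
\frac{c\,k^{\alpha+1}}{\log K}\le H(k)\le Ck^{\alpha+1}\;,\quad
q(k)\ge\frac c{k\log K}\qquad(1\le k\le K)\;,\\
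q(k)\le C/k\quad(k\ge1)\;,\qquad q(k)\ge c/k\quad(hk\le1)\;,\\
k\,q(k)\to\alpha+1\quad\text{as }k\to\infty\,,\ hk\to0\;.
\end{gathered}
\end{equation}
Under ({\bf S}), $\log(1/I)$ is of order $k_h^{1-\gamma}$. The function
$\pi$ decreases from a fixed point up to $k_h$ and increases
afterwards, and $\log[\pi(K)/\pi(k_h)]$ is of order
$k_h^{(1-\gamma)/2}$. Hence
\begin{equation}
\label{02}
\pi(k)\lesssim\pi(j)\quad(j\le k\le K)\;,\qquad
\pi(k)\lesssim I\quad(k_h\le k\le K)\;,\qquad\bar s\lesssim1\;.
\end{equation}
In both cases $H(K)\sim H(\infty)=1/(ZI)$ and $cK\le\bar s=o(T)$.

\begin{lemma}
\label{s01}
We have $m\{k>k_h\}=o(1/T)$ and $m(0)\to1/Z$. The measure $m$ has mean
$\rho_c+\chi h+o(h)$ and bounded variance. Under $m$, the function
$\log(m/\nu)$ has mean $\chi h^2/2+o(h^2)$ and variance $O(h^2)$.
\end{lemma}

\begin{proof}
The mass of $\{k>k_h\}$ is $O(h^{\alpha-1}\log K)$ under ({\bf P}) and
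$\lesssim I$ under ({\bf S}). Under ({\bf P}),
$\sum_{j<k<K}k^2\pi(k)\le Cj^{3-\alpha}+Ch^{\alpha-3}\log K$. Under
({\bf S}), $\pi(k)\le C\exp\{-ck^{1-\gamma}\}$ for $k<K$. Therefore
$\psi(u)=\log\sum_{k<K}\nu(k)e^{uk}$ satisfies $\psi''\to\chi$
uniformly on $[0,\log\varphi]$. As $K\ge1/h$ and $\nu$ has a second
moment, $\psi(0)=o(h^2)$ and $\psi'(0)=\rho_c+o(h)$. Since
$\log(m/\nu)(k)=k\log\varphi-\psi(\log\varphi)$, Taylor's formula gives
the result.
\end{proof}

Only $O(T)$ sites will matter. By the first assertion, we may and do
assume from now on that the initial marginals are equal to $m$.

\smallskip\noindent{\bf Segments.} A \emph{segment} is the process on
$\{1,\dots,n\}$ in which particles enter site $1$ according to a
counting process $D_0$, independent of the initial configuration and of
the clocks. We call $D_0$ the input and $D_n$ the output. Every
interval of $\bb Z$ is a segment. Put $\tau_*=\min_{1\le x\le
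n}\tau_x$. Let $\bb Q_\lambda$ be the law of the Poisson process of
rate $\lambda$, and write $|_s$ for restriction to the time interval
$[0,s]$. The next lemma is a killed version of Burke's theorem
\cite{ke}.

\begin{lemma}
\label{s02}
Consider a segment with initial law $m^n$ and input $\bb Q_\varphi$.
The measure $\mb P[D_n|_s\in\cdot\,,\,\tau_*>s]$ has density $\mb
P[\tau_*>s\mid D_0|_s=\check\omega]$ with respect to $\bb
Q_\varphi|_s(d\omega)$, where $\check\omega$ is the time reversal of
$\omega$. Moreover,
\begin{equation}
\label{03}
\mb P\big[\,(D_n|_s,\eta(s))\in\cdot\,,\ \tau_*>s\,\big]\;\le\;
\bb Q_\varphi|_s\otimes m^n\;.
\end{equation}
\end{lemma}

\begin{proof}
The map $\eta_x(u)\mapsto\eta_{n+1-x}(s-u)$ exchanges the input and the
reversed output. It preserves the total jump rate
$\varphi+\sum_xg(\eta_x)$. Since $m(k)g(k)=\varphi\,m(k-1)$ for $1\le
k<K$, it preserves the probability density of every path on which
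$\tau_*>s$. Both claims follow, because the input is independent of the
initial configuration.
\end{proof}

The same reversal, without killing, gives Burke's theorem itself. If
the input is $\bb Q_\lambda$ and the initial law is the stationary
product measure of fugacity $\lambda$, then $\eta(s)$ has this same law
and is independent of $D_n|_s$, which has law $\bb Q_\lambda|_s$.

\smallskip\noindent{\bf Excursions.} A site with input $\bb Q_\varphi$
is a birth and death chain $\xi$, with birth rate $\varphi$, death rate
$g$ and scale function $H$. An excursion starts at $1$, and is
\emph{successful} if it reaches $K$, at a time $\sigma$, before $0$.
This has probability $1/H(K)$. Let
\begin{equation*}
r^+(k)=\frac{H(k+1)}{H(k)}=1+q(k)\;,\qquad
r^-(k)=\frac{H(k-1)}{H(k)}=1-\frac{\varphi\,q(k)}{g(k)}\;\cdot
\end{equation*}
Under the law $\widehat{\mb P}$ of a successful excursion the rates are
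$\varphi r^+$ and $gr^-$. The likelihood ratios which correspond to
these two changes of rate are
\begin{equation*}
M^+_u=e^{-\varphi\int_0^uq(\xi)}\prod_{\text{births }v\le u}
r^+(\xi(v-))\;,\qquad
M^-_u=e^{\varphi\int_0^uq(\xi)}\prod_{\text{deaths }v\le u}
r^-(\xi(v-))\;.
\end{equation*}
Their product is $H(\xi(u))$. An excursion spends at most
$\pi(k)/\varphi$ units of time at $k$ on average. Under $\widehat{\mb
P}$ this mean is multiplied by $H(k)$, so that
\begin{equation}
\label{04}
\widehat{\mb E}\int_0^\sigma\mb 1\{\xi(u)=k\}\,du\;\le\;1/q(k)\;.
\end{equation}

Under ({\bf S}), call an excursion \emph{good} if it is successful,
$\sigma\le\bar s$ and $M^-_\sigma\ge I^{-2/5}$. Under ({\bf P}), fix a
small $\epsilon>0$, put $\beta=(\alpha+1)/4>1$, and let $N(u)-1$ be the
number of births in $(0,u]$. Call an excursion good if it is
successful, $\sigma\le\bar s$, and for all $u\le\sigma$
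\begin{equation}
\label{05}
K^{-\epsilon}\le\frac{\xi(u)}{N(u)^{1/2}}\le K^\epsilon\;,\qquad
K^{-\epsilon}\le\frac{M^\pm_u}{N(u)^\beta}\le K^\epsilon\;.
\end{equation}

\begin{lemma}
\label{s03}
The $\widehat{\mb P}$-probability of the good excursions tends to one.
\end{lemma}

\begin{proof}
By \eqref{04}, $\widehat{\mb P}[\sigma>\bar s]\to0$. Let $F(r)=r\log
r-r+1$. Under $\widehat{\mb P}$, $\log M^+$ and $\log M^-$ have drifts
$\varphi F(r^+)\ge cq^2$ and $gF(r^-)\ge0$, and their sum at time
$\sigma$ is $\log H(K)$. Hence $\widehat{\mb E}\int_0^\sigma
q(\xi)^2\le C\log H(K)$. The variances of the martingale parts obey the
same bound. The two drifts differ by at most $Cq^2(q+|g-\varphi|)$.
Given $\epsilon'>0$, this is less than $\epsilon'q^2$ outside a fixed
finite set, in which the mean time spent is bounded by \eqref{04}. Thus
\begin{equation}
\label{06}
\widehat{\mb E}\sup_{u\le\sigma}\big|\log M^\pm_u-\tfrac12\log
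H(\xi(u))\big|=o(\log I^{-1})\;.
\end{equation}
This proves the lemma under ({\bf S}).

Assume ({\bf P}). By \eqref{01} and \eqref{06}, it suffices to show
that $N(u)$, $1+u$ and $\xi(u)^2$ agree on $[0,\sigma]$ up to
arbitrarily small powers of $K$. For the first two this holds because
the birth rate lies in $[1,C]$. The drift of $\xi^2$ is at most $C\log
K$, so that $\xi^2$ exceeds $K^{\epsilon'}(1+u)$ before time
$u\wedge\sigma$ with probability at most $CK^{-\epsilon'}\log K$. By
\eqref{04}, the hitting time of $k$ has mean at most $Ck^2\log K$. The
probability of going down from $k$ to $j$ is at most $H(j)/H(k)\le
C(j/k)^{\alpha+1}\log K$. A union bound over the $O(\log K)$ dyadic
values of $u\le2\bar s$ and of $k\le K$ concludes the proof.
\end{proof}

\begin{lemma}
\label{s04}
Let $\xi(0)$ have law $m$, let $\tau$ be the hitting time of $K$, and
let $\bar s\ll s\ll1/I$. Let $\mc A_s$ be the event that $\tau\le s$
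and that $\tau$ is the end of a good excursion. Then $\mb P[\tau\le
s]\sim\mb P[\mc A_s]\sim Is$.
\end{lemma}

\begin{proof}
The chain hits $K$ before $0$ with probability
$\sum_km(k)H(k)/H(K)\le CI\bar s$. Otherwise $\tau$ is the end of an
excursion, whose starting time has density $\varphi\,\mb
P[\xi(u)=0,\tau>u]/H(K)$. By \eqref{03}, $\mb P[\xi(u)=0,\tau>u]$ lies
between $m(0)-\mb P[\tau\le u]$ and $m(0)$. The upper bound gives $\mb
P[\tau\le s]\le Is(1+o(1))$. Hence the density is $I(1+o(1))$ uniformly
on $[0,s]$. Integrate it over $[0,s-\bar s]$ and use Lemma \ref{s03}.
\end{proof}

\begin{lemma}
\label{s05}
Let $\xi(0)=K$ and $t>0$. Then, in probability,
\begin{equation*}
\sup_{u\le tT}\frac{|\xi(u)-hu|}{hT}\to0\;,\qquad
\frac1{h^2T}\int_0^{tT}[g(\xi(u))-1]^2\,du\to0\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $K_0=(K+k_h)/2$. Above $K_0$ we have $g\le\varphi-d$, where $d=h/2$
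under ({\bf P}) and $d=c(K-k_h)k_h^{-1-\gamma}$ under ({\bf S}). In
both cases $d(K-K_0)\to\infty$. By comparison with a random walk,
$\xi(u)\ge K_0+du/2$ for all $u$ with probability $1-o(1)$. On this
event $g(\xi(u))-1=o(h)$, at all times under ({\bf P}) and after a time
polynomial in $1/h$ under ({\bf S}). The martingale part of $\xi$ is of
order $\sqrt T=o(hT)$.
\end{proof}

\section{Nucleation}
\label{sec4}

The result of this section says that the nucleation rates of the sites
add up, and that the output of a segment is not biased by the absence
of nucleation.

\begin{proposition}
\label{s06}
Consider a segment with initial law $m^n$ and input $\bb Q_\varphi$,
where $n/L\to x>0$. For every $t>0$, in total variation,
\begin{equation*}
\big\|\,\mb P[D_n|_{tT}\in\cdot\,,\,\tau_*>tT]-e^{-xt}\,
\bb Q_\varphi|_{tT}\,\big\|\to0\;.
\end{equation*}
\end{proposition}

Under ({\bf P}) we use a second moment computation restricted to good
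excursions, in the spirit of \cite{be}. It involves two copies of a
site with the same input, and the following estimate will show that it
is costly for them to stay close.

\begin{lemma}
\label{s07}
Assume {\rm({\bf P})}. Let $(X,Y)$ be the chain on $\{1,2,\dots\}^2$ in
which both coordinates increase together at rate
$\varphi\sqrt{r^+(X)r^+(Y)}$, and each one decreases alone at rate
$gr^-$. Let $\mc J(u)=\int_0^u[q(X)-q(Y)]^2$, and let $\varsigma$ be
the exit time of $X$ from $(k/2,2k)$. There is $p>0$ such that, for $h$
small, $K^{1/4}\le k\le K^{1/2}$ and all $y\ge1$,
\begin{equation*}
\mb E_{(k,y)}[1\wedge\mc J(\varsigma)]\ge p\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\varsigma'$ be the minimum of $\varsigma$, of $\lambda k^2$ and of
the time at which $\mc J$ reaches $1$. Up to $\varsigma'$, the drift of
$X$ is bounded by $C/k+C|q(X)-q(Y)|$, so its integral is at most
$C\sqrt\lambda\,k$. The martingale part has variance at most $C\lambda
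k^2$. Fix $\lambda$ so small that $\mb P[\varsigma'=\varsigma]\le1/2$.
If $\mb P[\mc J(\varsigma')=1]\ge1/4$ we are done. Otherwise $\mb
E\varsigma'\ge\lambda k^2/4$.

Let $\Delta=(X-Y)/k$. For $d<1/8$, take a smooth function $\psi$ with
values in $[0,4d^2]$, equal to $\Delta^2$ for $|\Delta|\le d$ and
constant for $|\Delta|\ge2d$. Births do not change $\Delta$, and both
death rates are $1+O(1/k)$ when $|\Delta|\le3d$. If $d$ is small, the
drift of $\psi(\Delta)$ is therefore at least $k^{-2}$ when
$|\Delta|\le d/2$, and it is always at least $-C_dk^{-2}$. By
\eqref{01}, $|q(X)-q(Y)|\ge c_d/k$ when $|\Delta|\ge d/2$. Dynkin's
formula gives $4d^2\ge\lambda/4-C'_d\,\mb E\mc J(\varsigma')$. Choose
$4d^2\le\lambda/8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{s06} under {\rm({\bf P})}]
Let $s=tT$.

\smallskip\noindent{\bf Step 1. Reduction to one site.} Let $\mc K$ be
the sub-Markov kernel which sends the input of a site to its output,
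both on $[0,s]$, with killing if $\tau\le s$. It suffices to show that
$\|\bb Q_\varphi\mc K-(1-Is)\bb Q_\varphi\|=o(IT)$, for then $\|\bb
Q_\varphi\mc K^n-(1-Is)^n\bb Q_\varphi\|=o(nIT)=o(1)$. By Lemmas
\ref{s02} and \ref{s04}, this holds if $\mb P[\mc A_s\mid D_0]$ has
variance $o((IT)^2)$. Let $\xi$, $\tilde\xi$ be two copies of the site,
independent given the input. We have to prove that
\begin{equation}
\label{07}
\mb P[\mc A_s\cap\tilde{\mc A}_s]\le(Is)^2(1+o(1))\;.
\end{equation}
Let $w$, $\tilde w$ be the starting times of the two good excursions.
At the price of a factor $2$, assume that $w\le\tilde w$.

\smallskip\noindent{\bf Step 2. Disjoint excursions.} After time
$\tau$, the chain $\tilde\xi$ dominates the birth and death chain with
birth rate $1$ started from $0$, which does not depend on $h$ and has
invariant law $\nu$. Hence its mean time at $0$ during $(\tau,s]$,
given the past, is at most $(s-w)/Z+o(T)$. It thus starts a successful
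excursion in this interval with probability at most $I(s-w)+o(IT)$. The
density of $w$ is at most $I(1+o(1))$, so the case $\tilde w>\tau$
contributes at most $(Is)^2(1/2+o(1))$.

\smallskip\noindent{\bf Step 3. Overlapping excursions.} Start the pair
from $(1,y)$, $y\ge1$. Let $w_i$ be the time of the $i$-th birth, with
$w_0=0$. Let $\mc B_i$ be the event that the excursion of $\xi$ is
good, that $w_i\le\sigma$, and that $\tilde\xi$ starts a good excursion
at time $w_i$. The case $\tilde w\le\tau$ contributes at most $\varphi
s\sup_y\sum_i\mb P[\mc B_i]$. Since $I^2T=K^{-6\beta+o(1)}$, the bound
\eqref{07} follows if
\begin{equation}
\label{08}
\sup_y\sum_{i\ge0}\mb P[\mc B_i]\le K^{-6\beta-c}\;.
\end{equation}

Let $\tilde M^\pm$ be the likelihood ratios of $\tilde\xi$ computed
from time $w_i$, and let $\tilde\sigma$ be the end of its excursion.
Below, constants do not depend on $\epsilon$. Multiply the death rate
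of each copy by $r^-$ during its excursion. Multiply the birth rate by
$r^+(\xi)$ up to $w_i$, and by $r^+(\tilde\xi)$ from $w_i$ to
$\tilde\sigma$. By \eqref{05}, the likelihood ratio of this change of
measure is, on $\mc B_i$,
\begin{equation*}
M^-_\sigma\,\tilde M^-_{\tilde\sigma}\,\tilde M^+_{\tilde\sigma}\,
M^+_{w_i}\;\ge\;K^{6\beta-C\epsilon}(1+i)^\beta\;.
\end{equation*}
Therefore
\begin{equation}
\label{09}
\mb P[\mc B_i]\le K^{-6\beta+C\epsilon}(1+i)^{-\beta}\;.
\end{equation}

For $i\le K^{1/8}$ we need a little more. Let $\varrho>w_i$ be the time
at which $\xi$ hits $\lfloor K^{1/2}\rfloor$. On $\mc B_i$, \eqref{05}
shows that $\varrho<\tilde\sigma$. Modify the previous change of
measure by letting the pair evolve as in Lemma \ref{s07} during
$(w_i,\varrho]$, and call the new law $\mb P^*$. On $\mc B_i$ the
likelihood ratio is now
\begin{equation*}
M^-_\sigma\,\tilde M^-_{\tilde\sigma}\,\tilde M^+_{\tilde\sigma}
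\Big(\frac{M^+_{w_i}M^+_\varrho}{\tilde M^+_\varrho}\Big)^{1/2}
e^{\mc I}\;,\qquad
\mc I=\frac\varphi2\int_{w_i}^\varrho
\Big(\sqrt{r^+(\xi)}-\sqrt{r^+(\tilde\xi)}\,\Big)^2\;.
\end{equation*}
By \eqref{05} it is at least $K^{6\beta-C\epsilon}e^{\mc I}$. The
integrand of $\mc I$ is at least $c[q(\xi)-q(\tilde\xi)]^2$. Apply
Lemma \ref{s07} at the hitting times by $\xi$ of the dyadic integers
$k\in[K^{1/4},K^{1/2}/4]$. The corresponding time intervals are
disjoint and contained in $(w_i,\varrho]$, and there are at least
$c\log K$ of them. Thus $\mb E^*e^{-\mc I}\le K^{-c_1}$, with $c_1>0$
independent of $\epsilon$, and
\begin{equation}
\label{10}
\mb P[\mc B_i]\le K^{-6\beta+C\epsilon-c_1}\;,\qquad i\le K^{1/8}\;.
\end{equation}
As $\beta>1$, \eqref{09} and \eqref{10} bound the sum in \eqref{08} by
\begin{equation*}
CK^{-6\beta+C\epsilon}\big\{K^{-c_1(1-1/\beta)}+K^{-(\beta-1)/8}\big\}\;.
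\end{equation*}
It remains to choose $\epsilon$ small.
\end{proof}

Under ({\bf S}) we average over space, by integrations by parts similar
to those of \cite{jam}. We use the following estimate \cite[Lemma
2.4]{klo}, which does not require reversibility. If a stationary Markov
process has Dirichlet form $\mc D$, and $\<U,f\>^2\le C_U\mc D(f)$ for
all $f$, then
\begin{equation}
\label{11}
\mb E\sup_{v\le s}\Big(\int_0^vU(\eta(u))\,du\Big)^2\le24\,s\,C_U\;.
\end{equation}

\begin{proof}[Proof of Proposition \ref{s06} under {\rm({\bf S})}]
Let $\Psi(v)=\mb P[\tau_*>v\mid D_0]$. By Lemma \ref{s02}, we have to
show that $\Psi(tT)\to e^{-xt}$ in $L^1$.

\smallskip\noindent{\bf Step 1. A stationary process.} Replace $g(k)$
by $2$ for $k\ge K$, and call the new rates $\hat g$. The segment now
has a stationary law $\hat m^n$, where $\hat m$ conditioned on
$\{k<K\}$ is $m$, and $\hat m\{k\ge K\}\lesssim I$. As $n\hat m\{k\ge
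K\}\to0$, we may work with the stationary process. By Burke's theorem
each coordinate is then a birth and death chain.

Put $B_yf(\eta)=f(\eta+\delta_y)-f(\eta)$ and $\omega_y=\hat
g(\eta_y)/\varphi-1$ for $1\le y\le n$, and $B_y=0$, $\omega_y=0$ for
other $y$. In $L^2(\hat m^n)$,
\begin{equation}
\label{12}
\mc D(f)=\frac\varphi2\sum_{y=0}^n\|(B_{y+1}-B_y)f\|^2\;,\qquad
\<\zeta,B_yf\>=\<\zeta\omega_y,f\>
\end{equation}
whenever $\zeta$ does not depend on $\eta_y$. Moreover,
\begin{equation}
\label{13}
{\rm Var}(f)\lesssim\sum_y\|B_yf\|^2\;.
\end{equation}
By tensorization it suffices to check this for one site. Write
$f(k)-f(0)$ as a sum of increments, apply Schwarz inequality with
weights $(3/2)^{(j-K)^+}$, and use \eqref{02} and the geometric decay
of $\hat m$ beyond $K$.

\smallskip\noindent{\bf Step 2. Local events.} Choose $s_0\lesssim1$
with $s_0\gg\bar s+\hat m\{k\ge K\}/I$. Note that $s_0\gg\log I^{-1}$.
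Let $\ell=\lceil C_0s_0\rceil$ with $C_0$ large. For $\ell<y\le n$, let
$\mc A^y$ be the event that $\eta_y(0)<K$, that $\eta_y$ realizes $\mc
A_{s_0}$, and that at most $\ell$ particles reach $y$ during $[0,s_0]$.
By Lemma \ref{s04}, $\mb P[\mc A^y]\sim\mb P[\tau_y\le s_0]\sim Is_0$.

The process $M^-$ remains a supermartingale if the arrivals are given.
Summing over the possible starting times of the excursion, we see that
$\mc A^y$ has probability at most $\ell I^{2/5}$ given the initial
configuration and the evolution of the sites to the left of $y$.

Let $\mc A_0^y$ be the same event for the process on
$\{y-\ell,\dots,y\}$ with no input and the same clocks. By finite speed
of propagation it differs from $\mc A^y$ with probability at most
$e^{-cs_0}$. The events $\mc A_0^y$, $\mc A_0^{y'}$ are independent if
$|y-y'|>\ell$. Hence $\mc N=\sum_{y>\ell}\mb 1\{\mc A_0^y\}$ satisfies
$\mb E\mc N(\mc N-1)\lesssim nI^{7/5}+(nI)^2$, and consequently
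\begin{equation}
\label{14}
\mb E\,\big|\mb 1\{\tau_*\le s_0\}-\mc N\big|=o(nIs_0)\;.
\end{equation}
The function $V_y(\eta)=\mb P_\eta[\mc A_0^y]$ depends only on the
sites $y-\ell,\dots,y$. It satisfies $0\le V_y\lesssim I^{2/5}$ and
$\mb EV_y\sim Is_0$. Let $U=\sum_{y>\ell}V_y$.

\smallskip\noindent{\bf Step 3. An ergodic estimate.} We claim that
\begin{equation}
\label{15}
\mb E\sup_{v\le tT}\Big(\int_0^v[U(\eta(u))-\mb EU]\,du\Big)^2\to0\;.
\end{equation}
By \eqref{13} and the Riesz theorem, there are functions $\zeta_{y,z}$
of the sites $y-\ell,\dots,y$ such that
\begin{equation*}
{\rm Cov}(V_y,f)=\sum_{z=y-\ell}^y\<\zeta_{y,z},B_zf\>\;,\qquad
\|\zeta_{y,z}\|^2\lesssim\|V_y\|^2\lesssim I^{7/5}\;.
\end{equation*}
Taking $f=\eta_z$, and separating $\eta_z<K$ from $\eta_z\ge K$, we get
$|\mb E\zeta_{y,z}|\lesssim I$. Summing over $y$,
\begin{equation*}
{\rm Cov}(U,f)=\sum_z\<c_z+\zeta_z,B_zf\>\;.
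\end{equation*}
Here $c_z$ is a constant with $|c_z|\lesssim I$, and $\zeta_z$ is a
centered function of the sites within distance $\ell$ of $z$, with
$\|\zeta_z\|^2\lesssim I^{7/5}$.

Let $R=\lceil\sqrt T\rceil$, and let $\bar B_z$, $\bar\omega_z$ be the
averages of $B_y$, $\omega_y$ over $z+\ell<y\le z+\ell+R$. By
\eqref{12}, $U-\mb EU=U_1+U_2$, where
\begin{equation*}
U_1=\sum_z(c_z\omega_z+\zeta_z\bar\omega_z)\;,\qquad
\<U_2,f\>=\sum_z\<\zeta_z,(B_z-\bar B_z)f\>\;.
\end{equation*}
If $|z-z'|>2\ell$, then $\zeta_z$, $\zeta_{z'}$ are orthogonal, and so
are $\zeta_z\bar\omega_z$, $\zeta_{z'}\bar\omega_{z'}$. Thus
$\|U_1\|^2\lesssim nI^2+nI^{7/5}/R$. Write $\bar B_z-B_z$ as a
combination of the $B_{y+1}-B_y$, $z\le y<z+\ell+R$, with coefficients
in $[0,1]$, and sum over $z$ first. This gives $\<U_2,f\>^2\lesssim
nRI^{7/5}\mc D(f)$. By stationarity and \eqref{11}, the left hand side
of \eqref{15} is
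\begin{equation*}
\lesssim T^3I^2+T^{5/2}I^{7/5}\lesssim I^{3/20}\;.
\end{equation*}

\smallskip\noindent{\bf Step 4. Conclusion.} The events $\mc A_0^y$ do
not involve the input. By \eqref{14}, applied at time $u$,
\begin{equation*}
\Psi(u)-\Psi(u+s_0)=\mb E[\,U(\eta(u))\mb 1\{\tau_*>u\}\mid D_0\,]
+o(nIs_0)
\end{equation*}
in $L^1$, uniformly in $u$. Integrate over $[0,v]$, divide by $s_0$,
and use \eqref{15} at time $v\wedge\tau_*$. As $\mb EU\sim nIs_0$ and
$nIT\to x$, we get $1-\Psi(v)=nI\int_0^v\Psi(u)\,du+o(1)$ in $L^1$,
uniformly in $v\le tT$. Gronwall's inequality completes the proof.
\end{proof}

\section{The speed of propagation}
\label{sec5}

The graphical construction bounds the speed of propagation by $\sup g$.
We need the sharp value $1/\chi$, with an exponentially small error.
This section concerns the critical fluid and does not involve $h$.
Weighted sums over nested regions, as in the proof below, were used for
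the entropy by Fritz \cite{fr}.

\begin{proposition}
\label{s08}
For every $v>1/\chi$ there are $\lambda$, $C>0$ with the following
property. Consider a segment with initial law $\nu^n$ and input $\bb
Q_1$. Let $X$ be a square integrable function of $\eta(0)$ and $D_0$
with $\mb E[X\mid\eta(0)]=0$. Then, for all $n\ge1$ and $r>0$,
\begin{equation*}
\big\|\,\mb E[X\mid D_n|_r]\,\big\|^2\le
Ce^{-\lambda(n-vr)}\|X\|^2\;.
\end{equation*}
\end{proposition}

Let $B_x$ be as above, $\nabla_x=B_{x+1}-B_x$, and
$\omega_x=g(\eta_x)-1$. We begin with a one block estimate.

\begin{lemma}
\label{s09}
For every $v'>1/\chi$ there are $\ell$ and $C_0$ such that, for all $f$
in $L^2(\nu^\ell)$,
\begin{equation*}
\<\omega_\ell,f\>^2\le\frac{v'}\ell\,{\rm Var}(f)
+C_0\sum_{x=1}^{\ell-1}\|\nabla_xf\|^2\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $S=\eta_1+\dots+\eta_\ell$. Write $g(k)-1=(k-\rho_c)/\chi+w(k)$,
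where $w$ is orthogonal to the affine functions in $L^2(\nu)$. We claim
that $\ell\,\|\mb E[w(\eta_\ell)\mid S]\|^2\to0$ for every such $w$. By
symmetry this quantity is at most $\|w\|^2$, so we may assume that $w$
has finite support. Two summations by parts give a finitely supported
$\zeta$ such that, for all $F$ and distinct $x$, $y<\ell$,
\begin{equation*}
\begin{split}
\mb E[w(\eta_\ell)F(S)]&=
\mb E\big[\zeta(\eta_\ell)\{F(S+2)-2F(S+1)+F(S)\}\big]\\
&=\mb E[\zeta(\eta_\ell)\,\omega_x\omega_yF(S)]\;.
\end{split}
\end{equation*}
Averaging over $x$, $y$ yields $\|\mb E[w(\eta_\ell)\mid S]\|\le
C/\ell$, and the claim follows. Hence $\ell\,\|\mb E[\omega_\ell\mid
S]\|^2\to1/\chi$.

Let $G=(\omega_\ell-\mb E[\omega_\ell\mid S])\mb 1\{S\le k\}$. For
$\ell$, and then $k$, large enough, the centered function
$\omega_\ell-G$ has squared norm strictly less than $v'/\ell$. The
function $G$ is supported on finitely many level sets of $S$ and is
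centered on each. These sets are finite and connected by nearest
neighbor jumps, so that $\<G,f\>^2\le C\sum_{x<\ell}\|\nabla_xf\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{s08}]
By approximation, we may assume that $X$ is bounded and condition only
on the increments of $D_n$ over a finite partition of $[0,r]$. Let
$R(u)$ be the vector of these increments, counted up to time $u$. By
Burke's theorem, $(\eta(u),R(u))$ has a product law, with marginals
$\nu$ and Poisson. Norms refer to this law. Let $B_{n+1}$ be the
increment of a function when one is added to the current coordinate of
$R$. Let $\Pi_j$ be the conditional expectation given
$\eta_j,\dots,\eta_n,R$, and
\begin{equation*}
f=\mb E[X\mid\eta(u),R(u)]\;,\qquad f_j=\Pi_jf\;,\qquad
N_j(u)=\|f_j\|^2\;,\qquad1\le j\le n+1\;.
\end{equation*}

Let $j\ge2$ and let $F$ be a bounded function of
$\eta_j,\dots,\eta_n,R$. It changes only through the clocks of the
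sites $x\ge j-1$, which are independent of $X$. After a change of
variables,
\begin{equation*}
\frac d{du}\mb E[XF]=\sum_{x=j-1}^n\<B_xf,\nabla_xF\>+\<f,B_{n+1}F\>\;,
\qquad\frac d{du}\mb E[F]=\<1,B_{n+1}F\>\;.
\end{equation*}
The function $N_j$ is Lipschitz, because $f$ is bounded. Its derivative
is twice the first expression at $F=f_j$ minus the second one at
$F=f_j^2$. With $\Phi_j=\Pi_jB_{j-1}f=\Pi_j(\omega_{j-1}f)$, this gives
\begin{equation*}
\begin{split}
N_j'&=2\<\Phi_j,B_jf_j\>+2\sum_{x=j}^n\<B_xf_j,\nabla_xf_j\>
-\|B_{n+1}f_j\|^2\\
&=2\<\Phi_j,B_jf_j\>-\|B_jf_j\|^2-\sum_{x=j}^nd_{j,x}
\;\le\;\|\Phi_j\|^2-\sum_{x=j}^nd_{j,x}\;,
\end{split}
\end{equation*}
where $d_{j,x}=\|\nabla_xf_j\|^2$. Fix $v'\in(1/\chi,v)$ and apply
Lemma \ref{s09} to $f_{j-\ell}$ as a function of the sites
$j-\ell,\dots,j-1$. For $j>\ell$ we obtain
\begin{equation}
\label{16}
N_j'\le\frac{v'}\ell(N_{j-\ell}-N_j)+
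C_0\sum_{x=j-\ell}^{j-2}d_{j-\ell,x}-\sum_{x=j}^nd_{j,x}\;.
\end{equation}

Let $k=\lceil2C_0\ell\rceil$ and $j_0=\ell+k$. We may assume $n>j_0$.
Choose $\lambda>0$ with $e^{\lambda j_0}\le2$ and
$v'(e^{\lambda\ell}-1)\le v\lambda\ell$, and put
$\mc W=\sum_{j=j_0+1}^{n+1}e^{\lambda j}N_j$. For $i\le x$,
$d_{i,x}=\|\Pi_i\nabla_xf\|^2$ is non-increasing in $i$. So
$d_{j-\ell,x}$ is at most the average of $d_{i,x}$ over $j-j_0<i\le
j-\ell$. Each pair $(i,x)$ arises from at most $\ell$ values of $j$.
Hence the weighted sum of the middle terms in \eqref{16} is at most
\begin{equation*}
\sum_{i\ge2}e^{\lambda i}\sum_{i\le x<(i+j_0)\wedge n}d_{i,x}\;.
\end{equation*}
The terms with $i>j_0$ are absorbed by the last sum in \eqref{16}. The
others are bounded in number, and each is at most $C\|X\|^2$ since
$B_x$ is a bounded operator for $x\le n$. Thus $\mc W'\le\lambda v\mc
W+C\|X\|^2$. As $\mc W(0)=0$, we conclude that $e^{\lambda
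n}N_{n+1}(r)\le Ce^{\lambda vr}\|X\|^2$.
\end{proof}

\section{Proof of Theorems \ref{mt1} and \ref{mt2}}
\label{sec6}

We first consider the process on $\{1,2,\dots\}$ with input $\bb Q_1$.
Fix $x_*>0$ and let $t_*=x_*+2$. All counting processes are restricted
to $[0,t_*T]$. Entropies are measured in the unit
\begin{equation*}
\mc E=h^2T/2\;,\qquad\text{which satisfies}\qquad T^c\le\mc E=o(T)\;.
\end{equation*}
In particular, a union of polynomially many (in $T$) events of
probability $e^{-c\mc E}$ is negligible. We say that a counting process
$D$ has \emph{profile $\theta$ up to $\epsilon$} if
$J_D(t)=[D(tT)-tT]/hT$ satisfies $|J_D(t)-t\wedge\theta|\le\epsilon$
for all $t\le t_*$.

A current $\varphi$ during $[0,\theta T]$ costs $\theta\mc E$ with
respect to $\bb Q_1$. If this is nearly the total cost, the current
must be critical afterwards.

\begin{lemma}
\label{s10}
Fix $\theta\le t_*$ and $0<\kappa\le1$. Let $\mu$ be a measure on
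counting processes with $\mu|_{\theta T}\le\bb Q_\varphi|_{\theta T}$
and $\mu\le e^{(\theta+\kappa)\mc E}\bb Q_1$. Outside a set of
$\mu$-measure $e^{-c\mc E}$, $D$ has profile $\theta$ up to
$C\sqrt\kappa$. Here $C$ depends only on $t_*$, and $c$ on $t_*$ and
$\kappa$.
\end{lemma}

\begin{proof}
By the first hypothesis and the exponential maximal inequality,
$|J_D(t)-t|\le\kappa$ on $[0,\theta]$ outside a set of measure
$e^{-c\mc E}$. Under $\bb Q_1$, the events
$\{J_D(\theta)\ge\theta-\kappa\}$ and
$\{\sup_{t\ge\theta}|J_D(t)-J_D(\theta)|\ge2\sqrt{\kappa t_*}\}$ are
independent. By the same inequality, their probabilities are at most
$e^{-(\theta-2\kappa-o(1))\mc E}$ and $e^{-(4\kappa-o(1))\mc E}$. Their
intersection has $\mu$-measure at most $e^{-(\kappa-o(1))\mc E}$.
\end{proof}

Fix a small $\delta>0$, and let $\delta'=\delta(1+\delta)$ and
$n=\lceil\delta'L\rceil$. For $0\le j\le x_*/\delta'$, the $j$-th
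\emph{block} is $\{jn+1,\dots,(j+1)n\}$. Define random variables
$\Theta_j\in\delta\bb N$ as follows. Put $\Theta_0=0$. Let $z_j$ be the
leftmost site of the $j$-th block with $\tau_{z_j}\le\Theta_jT$. If it
exists, $\Theta_{j+1}$ is the number $s\in\delta\bb N$ such that
$sT<\tau_{z_j}\le(s+\delta)T$. Otherwise put $z_j=\infty$ and
$\Theta_{j+1}=\Theta_j+\delta$.

We compare $\Theta$ with the Markov chain which starts at $0$ and goes
from $\theta$ to each $s\in\delta\bb N\cap[0,\theta)$ with probability
$\delta\delta'$, and to $\theta+\delta$ with probability
$1-\delta'\theta$. Let $p(\bs\theta)$ be the probability of the path
$\bs\theta=(\theta_0,\dots,\theta_j)$ for this chain. In what follows
$C$ does not depend on $\delta$, while $c$ and $o(1)$ may.

\begin{proposition}
\label{s11}
For $h$ small there are random weights $1=W_0\ge W_1\ge\dots\ge0$,
where $W_j$ depends only on the input and on the evolution of the sites
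$x\le jn$, with the following properties. The measures
\begin{equation*}
\mu_{\bs\theta}=\mb E\big[\,W_j\,;\,(\Theta_0,\dots,\Theta_j)
=\bs\theta\,,\ D_{jn}\in\cdot\,\big]
\end{equation*}
satisfy
\begin{enumerate}
\item[(a)] $\mu_{\bs\theta}|_{\theta_jT}\le p(\bs\theta)\,\bb
Q_\varphi|_{\theta_jT}$;
\item[(b)] $\mu_{\bs\theta}\le\exp\{(\theta_j+6\delta+2j\delta^2)\mc
E\}\,\bb Q_1$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(c)] $\mb E[W_j-W_{j+1}]\le C\delta^{3/2}+o(1)$;
\item[(d)] if $W_{j+1}>0$ and $x$ is in the $j$-th block, then, up to
$C\sqrt\delta$, $D_x$ has profile $\Theta_j$ for $x<z_j$ and profile
$\Theta_{j+1}$ for $x\ge z_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Properties (a) and (b) hold for $j=0$. Assume them at level $j$, fix
$\bs\theta$, and write $\theta=\theta_j$, $p=p(\bs\theta)$,
$\mu=\mu_{\bs\theta}$. The $j$-th block is a segment with input $\mu$.
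Label its sites $1,\dots,n$. We obtain $W_{j+1}$ from $W_j$ by
\emph{discarding} events, that is, by setting the weight to zero on
them, and by one final multiplication. We show that the mass lost is at
most $Cp\delta^{3/2}+o(1)$. As there are finitely many $\bs\theta$,
this gives (c).

\smallskip\noindent{\bf Step 1. To the left of the nucleus.} By Lemma
\ref{s01}, $\sum_{x\le n}\log(m/\nu)(\eta_x(0))$ has mean
$(\delta'+o(1))\mc E$ and variance $O(\mc E)$. By Kolmogorov's
inequality, after discarding a mass $o(1)$, the initial density with
respect to the critical measure is at most $e^{(\delta+2\delta^2)\mc
E}$ on every subinterval of the block. By Burke's theorem, on any such
subinterval,
\begin{equation}
\label{17}
\text{input}\le e^{u\mc E}\bb Q_1\quad\Longrightarrow\quad
\text{output}\le e^{(u+\delta+2\delta^2)\mc E}\bb Q_1\;.
\end{equation}
Fix $0\le x\le n$ and consider the event that none of the sites
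$1,\dots,x$ nucleates by time $\theta T$. On this event, by (a) and
\eqref{03},
\begin{equation}
\label{18}
\text{the law of }D_x|_{\theta T}\text{ is at most }
p\,\bb Q_\varphi|_{\theta T}\;.
\end{equation}
By (b), \eqref{17} and Lemma \ref{s10}, after discarding a mass $o(1)$,
each such $D_x$ has profile $\theta$ up to $C\sqrt\delta$. This is the
first half of (d).

\smallskip\noindent{\bf Step 2. A block without nucleus.} Let $\mc
F=\{\tau_*>\theta T\}$, the event on which
$\Theta_{j+1}=\theta+\delta$. Here (b) at level $j+1$ follows from
\eqref{17}. To prove (a), let $\mu'$ be the input which agrees with
$\mu$ on $[0,\theta T]$ and continues as an independent Poisson process
of rate $\varphi$. Then $\mu'\le p\,\bb Q_\varphi$. Under the law of
the critical stationary segment, put
\begin{equation*}
X=f_0(\eta(0))\,\frac{d(\mu-\mu')}{d\bb Q_1}(D_0)\,\mb 1\{\mc F\}\;,
\end{equation*}
where $f_0$ is the initial density, truncated as in Step 1. Then
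$\|X\|^2\le e^{C\mc E}$, and $X$ has mean zero given the history up to
time $\theta T$.

Condition $X$ on $D_n|_{\theta T}$, on $\eta(\theta T)$ and on the
input after time $\theta T$. By Burke's theorem these three variables
are independent. For each value of the first one, apply Proposition
\ref{s08} from time $\theta T$, with $r=\delta T$ and
$v=(1+\delta/2)/\chi$. As $n-vr\ge cT$,
\begin{equation*}
\big\|\,\mb E[X\mid D_n|_{(\theta+\delta)T}]\,\big\|^2\le
e^{C\mc E-cT}\to0\;.
\end{equation*}
Thus, on $\mc F$, the inputs $\mu$ and $\mu'$ produce the same law for
$D_n|_{(\theta+\delta)T}$, up to $o(1)$ in total variation. For $\mu'$,
Proposition \ref{s06} bounds this law by
$pe^{-\delta'(\theta+\delta)}\bb Q_\varphi$ plus a measure of mass
$p\delta\delta'+o(1)$, the latter accounting for $\theta
T<\tau_*\le(\theta+\delta)T$. So the law exceeds
$p(1-\delta'\theta)\bb Q_\varphi|_{(\theta+\delta)T}$ by a mass of at
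most $Cp\delta^2+o(1)$. Remove the excess by multiplying the weight by
a function of the output with values in $[0,1]$. This gives (a).

\smallskip\noindent{\bf Step 3. The nucleus survives.} Let now $z$ be
the leftmost site which nucleates by time $\theta T$. By \eqref{18},
for each value of $z$ the law of $\eta_z$ on $[0,\theta T]$ is at most
$p$ times that of the chain of Section \ref{sec3}. Discard the event
$\tau_z>(\theta-C_1\sqrt\delta)T$, where $C_1$ is a large constant. By
\eqref{03} and Lemma \ref{s04}, its mass, summed over $z$, is at most
$Cp\delta^{3/2}$. By Lemmas \ref{s04} and \ref{s05}, after discarding a
mass $o(nIT)=o(1)$,
\begin{equation*}
\eta_z(\theta T)\ge(C_1\sqrt\delta-\delta)hT\;,\qquad
\int_{\tau_z}^{\theta T}[g(\eta_z)-1]^2\le\delta\mc E/4\;.
\end{equation*}
By Step 1, the input of $z$ during $(\theta T,u]$ is at least $u-\theta
T-C\sqrt\delta\,hT$. The martingale $D_z-\int g(\eta_z)$ stays below
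$\delta hT$ in absolute value, except with probability $e^{-c\mc E}$.
Discard the exception. Since $g(k)-1=o(h)$ for $k\ge\delta hT$, it
follows, if $C_1$ is large, that $\eta_z\ge\delta hT$ on $[\theta
T,t_*T]$. If $u$ is the integer such that $u<\tau_z\le u+1$, we have
therefore
\begin{equation}
\label{19}
\int_u^{t_*T}[g(\eta_z)-1]^2\le\delta\mc E/2\;.
\end{equation}

\smallskip\noindent{\bf Step 4. The output of the nucleus.} Fix $z$,
$u$ and the value $s$ of $\Theta_{j+1}$, so that $u\le(s+\delta)T$. Let
$\mb P'$ be the law under which departures from $z$ occur at rate $1$
after time $u$. Under $\mb P'$ the variable $\eta_z$ may become
negative, and we set $g=0$ on the negative integers. The density
$\Lambda=d\mb P/d\mb P'$ is given by Girsanov's formula, and
$\Lambda^2\exp\{-\int_u^{t_*T}[g(\eta_z)-1]^2\}$ has $\mb P'$-mean at
most one. So the event that \eqref{19} holds and
$\Lambda>e^{\delta\mc E}$ has $\mb P$-probability at most
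$e^{-\delta\mc E/2}$. Discard it.

By \eqref{18} and \eqref{03}, the law of $D_z|_u$ on $\{\tau_z>u\}$ is
at most $\bb Q_\varphi|_u$. The density of this measure with respect to
$\bb Q_1|_u$ is at most $e^{(s+2\delta)\mc E}$, outside a set of
measure $e^{-c\mc E}$ which we discard as well. Under $\mb P'$ the rest
of $D_z$ is an independent Poisson process of rate $1$. Hence the law
of $D_z$ on what remains is at most $e^{(s+3\delta)\mc E}\bb Q_1$. The
sum over $u$ and $z$ costs a factor smaller than $e^{\delta\mc E}$. By
\eqref{17}, for every $x\le n$ the law of $D_x$ on $\{z\le
x,\,\Theta_{j+1}=s\}$ is at most $e^{(s+6\delta)\mc E}\bb Q_1$. For
$x=n$ this gives (b).

\smallskip\noindent{\bf Step 5. To the right of the nucleus.} By
\eqref{18}, \eqref{03} and Lemma \ref{s04}, for fixed $z$ and $s$ the
law of $D_z|_{sT}$ is at most $(1+o(1))\,p\,\delta IT\,\bb
Q_\varphi|_{sT}$. Discard the event that a site of the block to the
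right of $z$ nucleates by time $sT$. For the input $\bb Q_\varphi$ this
event has probability at most $C\delta$, by the same two results. The
total mass lost is at most $C(t_*/\delta)\cdot n\cdot p\,\delta
IT\cdot\delta\le Cp\delta^2$. By \eqref{03}, the bound on the law of
$D_z|_{sT}$ now extends to all $D_x|_{sT}$, $z\le x\le n$.

Lemma \ref{s10} and Step 4 give the second half of (d), after
discarding a mass $o(1)$. Finally, summing over $z$, the law of
$D_n|_{sT}$ is at most $(1+o(1))\,p\,\delta\delta'\,\bb
Q_\varphi|_{sT}$. Multiplying the weight by $1-o(1)$ yields (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt1}]
By (c), the last weight has mean at least $1-C\sqrt\delta-o(1)$. The
mass of $\mu_{\bs\theta}$ is bounded by $\mb P[\Theta=\bs\theta]$ and,
in view of (a), by $p(\bs\theta)$. Hence the law of $\Theta$ is within
$C\sqrt\delta+o(1)$ of $p$ in total variation. By (d), outside an event
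of probability $C\sqrt\delta+o(1)$, $J_h$ is uniformly within
$C\sqrt\delta$ of a step function of $x$ which takes the successive
values $t\mapsto t\wedge\Theta_j$ and makes one step in each block.

Let $h\downarrow0$ and then $\delta\downarrow0$. The chain $p$, with
steps of length $\delta'$, converges to the Markov process which starts
at $0$ and has generator
$F'(\theta)+\int_0^\theta[F(s)-F(\theta)]\,ds$. This process is
\begin{equation*}
\theta^0(x)=x\wedge\inf\{s+x-z:(z,s)\in\mc P\,,\ 0<z\le x\}\;.
\end{equation*}
So, on the half line, $J_h$ converges to $t\wedge\theta^0(x)$ on
$[0,x_*]\times[0,t_*]$.

Couple the process on $\bb Z$ with the one on the half line, using the
same clocks and the same initial values at positive sites.
Discrepancies enter at site $1$ and advance only when a clock rings.
Hence there is $x_1\ge t_0$, independent of $h$, such that with
probability $1-o(1)$ the two processes agree at all sites $y\ge
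x_1L-1$ up to time $t_0T$. For $x\ge x_1$ and $t\le t_0$ we have
$t\wedge\theta^0(x)=t\wedge\theta(x)$. Take $x_*=x_1+x_0+1$ and use
translation invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
We have $\theta(0)>t$ if and only if $\mc P$ has no point in a triangle
of area $t^2/2$. This proves ({\bf A1}). By conservation of mass,
\begin{equation}
\label{20}
\eta_y(tT)=\eta_y(0)+D_{y-1}(tT)-D_y(tT)\;.
\end{equation}
As $\eta_y(0)\le k_h=o(hT)$, the variable $\eta_y(tT)/hT$ is, up to a
uniform $o(1)$, minus the jump of $J_h(\cdot,t)$ at $y/L$. Skorohod
convergence implies the convergence of the point processes of jumps. A
point $(z,s)$ of $\mc P$ with $s<t\wedge\theta(z-)$ produces a jump of
size $t\wedge\theta(z-)-s$. The intensity of jumps of size $u$ is thus
$\mb P[t\wedge\theta(0)>u]=e^{-u^2/2}\mb 1\{u<t\}$, which gives ({\bf
A2}).

To prove ({\bf A3}), sum \eqref{20} over $0<y\le xL$. By Lemma
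\ref{s01}, the initial excess mass divided by $hT$ tends to $x$. The
limit is therefore $x+t\wedge\theta(0)-t\wedge\theta(x)$. This equals
the stated expression, because $\theta$ has slope one between its
jumps.
\end{proof}

\end{document}
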